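# Hearing the shape of a smooth sphere of revolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every smooth metric of revolution on $S^n$, $n\ge2$, is determined by its Laplace spectrum among all smooth metrics of revolution. No analyticity, convexity or mirror symmetry is assumed. The main step is to show that the equivariant spectrum determines every smooth metric of revolution on $S^n$, without exception. The analogous statement is false in genus one: every conformal class on the 2-torus contains arbitrarily large families of equivariantly isospectral, non-isometric smooth metrics.

## 1. Introduction

A *metric of revolution* on $S^n$ is a smooth $O(n)$-invariant metric
$$g=ds^2+f(s)^2g_{S^{n-1}},\qquad 0\le s\le L .$$
Here $f$ is smooth, odd, $2L$-periodic and positive on $(0,L)$, with $f'(0)=1=-f'(L)$. For $n=2$ these are exactly the toric Kähler metrics on $\mathbb{CP}^1$.

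Put $\nu=(n-2)/2$, and give the spherical harmonics of degree $l$ on $S^{n-1}$ the *label* $m=l+\nu$. Let
$$\Sigma_m=\{\lambda_0(m)<\lambda_1(m)<\cdots\}$$
be the eigenvalues of $\Delta_g$ with label $m$. The labelled family $(\Sigma_m)$ is the *equivariant spectrum*. The ordinary spectrum is its union, with multiplicities and with the labels forgotten.

Guillemin, Uribe and Wang [GUW] show that the equivariant spectrum determines the symbol of an invariant Toeplitz operator on a toric variety. Their reduced phase spaces are points, so the leading semiclassical term suffices. The corresponding geometric question is whether the equivariant spectrum of the Laplacian determines a toric Kähler metric [DGS1, Question 1.5].

For that question even the full semiclassical trace expansion is insufficient. Its coefficients are integrals of local densities, so they do not change when two bumps slide along a cylindrical part of a sphere.

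### Previous results

*Ordinary spectrum.* Brüning and Heintze [BH] proved uniqueness among mirror-symmetric surfaces of revolution. Zelditch [Z] proved it within a class of real-analytic metrics of revolution on $S^2$ having a single equator, a twist condition and simple length spectrum. He asked whether analyticity can be relaxed to smoothness, whether non-simple profiles can be treated, and what happens in higher dimensions.

*Equivariant spectrum.* On $S^2$, Dryden, Guillemin and Sena-Dias [DGS2] treated the case where $1/f^2$ is even and convex in the moment coordinate. Dryden, Macedo and Sena-Dias [DMS] treated the class where it is a single well, and left several wells open. Zelditch attributes earlier joint-spectrum results to Kac, Bérard and Gurarie, which I have not consulted. The recent account in [AM] lists [BH], [Z] and [DMS] as the known rigidity theorems.

*Isospectral surfaces.* Smooth examples exist in every genus at least two [Bu, BT, BK]. I know of no earlier smooth example in genus one. Length-isospectral tori are constructed in [HKLV].

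### New results

Scale so that $L=\pi$. Metrics of revolution then correspond, through
$$f^{-2}=\sin^{-2}s+U(s),$$
to the elements of the open convex set $\mathcal U$ of smooth even $2\pi$-periodic functions with $1+U\sin^2 s>0$. Write $g_U$ for the metric.

**Theorem 1.** *Let $n\ge2$. Let $U=\sum_{i\ge0}\xi_i\cos(is)$, where the $\xi_i$ are any independent random variables with densities such that $U\in\mathcal U$ almost surely. Then, almost surely, every metric of revolution on $S^n$ with the same ordinary spectrum as $g_U$ is isometric to $g_U$.*

No genericity is required of the competing metric. Taking $\xi_i$ uniform within $\varepsilon e^{-i}$ of the coefficients of a given function shows that the spectrally determined metrics are $C^\infty$-dense.

**Theorem 2.** *Let $g,\tilde g$ be any metrics of revolution on $S^n$, $n\ge2$. Suppose $\Sigma_m=\tilde\Sigma_m$ for a set of positive labels with $\sum 1/m=\infty$. Then $g$ and $\tilde g$ are isometric.*

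Together with the remark ending §5, this settles [DGS1, Question 1.5] in complex dimension one.

**Theorem 3.** *For every flat 2-torus and every $N$, there are $2^{N-1}$ pairwise non-isometric smooth metrics, conformal and arbitrarily $C^\infty$-close to the flat one, which are invariant under a common circle action and have the same equivariant spectrum. In particular they are isospectral.*

We do not treat competitors without symmetry, or toric Kähler metrics in higher dimensions. We also do not know whether the exceptional set in Theorem 1 is empty.

The use of two semiclassical terms in §3 follows Colin de Verdière [CdV] and [DMS]. Complex angular momentum goes back to Regge; see [DKN] for its use on warped products. The main new steps are the use of exponentially small terms (§4), the recovery of norming constants at the poles from eigenvalues (§5), and the recovery of the labels (§6).

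## 2. The separated equation

Write an eigenfunction as $F(s)$ times a spherical harmonic. Then $Y=f^{\nu+1/2}F$ is an eigenfunction of the Friedrichs operator $H_m=-\partial_s^2+V_m$ on $(0,L)$, where
$$V_m=\frac{m^2-\frac14}{f^2}+\Big(\nu+\frac12\Big)\frac{f''}{f}+\Big(\nu^2-\frac14\Big)\frac{f'^2-1}{f^2}. \tag{1}$$
The last two terms are smooth and even at both ends. This defines $\lambda_k(m)$ for all real $m\ge0$.

We also use the conformal coordinate $x\in\mathbb R$, with $dx=ds/f$. Put $\rho=f^2$ and $u=f^{-1/2}Y$. The equation becomes
$$-u''+(m^2+q)u=\lambda\rho u,\qquad q=\frac{(\rho^{\nu/2})''}{\rho^{\nu/2}}-\nu^2, \tag{2}$$
in the Hilbert space $\mathcal H=L^2(\mathbb R,\rho\,dx)$.

Near $\pm\infty$ we have $\rho=R_\pm(e^{\mp2x})$, with $R_\pm$ smooth, $R_\pm(0)=0$ and $c_\pm:=R_\pm'(0)>0$. Hence $q$ is also a smooth function of $e^{\mp2x}$ there, and $|q|\le C_0\rho$ for some constant $C_0$. Translating or reflecting $\rho$ does not change the isometry class.

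Write $[u,v]=uv'-u'v$, and use the same bracket for Cauchy data in $\mathbb C^2$. For $\operatorname{Re}m\ge0$, let $\varphi_\pm(m)=e^{\mp mx}y_\pm$ be the Jost solutions of (2), with $y_\pm\to1$ at $\pm\infty$. Thus
$$y_-(x)=1+\int_{-\infty}^x\frac{1-e^{-2m(x-x')}}{2m}\,(q-\lambda\rho)(x')\,y_-(x')\,dx'.$$
The kernel is bounded by $\min(x-x',1/|m|)$. The first bound shows that the $k$-th iterate is at most $(C(1+|\lambda|)e^{2x})^k/k!^2$. So $y_\pm$ and $y'_\pm$ are entire in $\lambda$, of order at most $1/2$. The second bound gives $y_\pm=1+O(1/|m|)$ and $y_\pm'=O(1)$ for fixed $\lambda$. Hence
$$A(m,\lambda):=[\varphi_+(m),\varphi_-(m)]=2m+O(1)\qquad(|m|\to\infty,\ \operatorname{Re}m\ge0). \tag{3}$$

For real $m\ge0$, the zeros of $A(m,\cdot)$ are the $\lambda_k(m)$. Let $e_k$ be real normalized eigenfunctions, and put $\ell_k^\pm=\lim_{x\to\pm\infty}e^{\pm mx}e_k$. Integrating $[\varphi_+,e_k]'=(\lambda-\lambda_k)\rho\varphi_+e_k$ gives
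$$\int\rho\,\varphi_+e_k\,dx=\frac{\ell_k^-A(m,\lambda)}{\lambda_k-\lambda},\qquad\text{hence}\qquad \partial_\lambda A(m,\lambda_k)=-\frac1{\ell_k^-\ell_k^+}. \tag{4}$$
In particular the zeros are simple.

**Lemma 1.** *The $\varphi_\pm(m)$ continue meromorphically to $m\in\mathbb C$, with at most simple poles at the negative integers. For each integer $j\ge1$,*
$$\varphi_\pm(-m)=\frac{C_j^\pm(\lambda)}{m-j}\,\varphi_\pm(j)+O(1)\qquad(m\to j).$$
*Here $C_j^\pm$ is a polynomial of degree exactly $j$ that depends only on the Taylor series of $R_\pm$ at $0$.*

*Proof.* Put $z=e^{2x}$ and expand $q-\lambda\rho\sim\sum_{i\ge1}(q_i-\lambda r_i)z^i$. The formal solution $y_-=\sum a_kz^k$ has $a_0=1$ and
$$4k(k+m)a_k=\sum_{i=1}^k(q_i-\lambda r_i)a_{k-i}.$$
After subtracting the terms with $k\le N$, the remainder satisfies a Volterra equation with source $O(z^{N+1})$. Its iteration converges for $\operatorname{Re}m>-N-1$, which gives the continuation.

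The residue of $\varphi_-$ at $m=-j$ solves (2) and equals $e^{jx}(\operatorname{Res}a_j+O(z))$. It is therefore $(\operatorname{Res}a_j)\varphi_-(j)$. The coefficient of $\lambda^j$ in $a_j$ is $(-c_-/4)^j/\big(j!\prod_{i=1}^j(m+i)\big)$, which has nonzero residue. The other end is symmetric. ∎

**Lemma 2.** *There are real polynomials $h_j$ and constants $\alpha,\beta$ such that, for each fixed $m\ge0$, as $\sigma\to+\infty$ and $k\to\infty$,*
$$\log A(m,-\sigma^2)\sim L\sigma-2m\log\sigma+\log\frac{4^m\Gamma(m+1)^2}{\pi(c_-c_+)^{m/2}}+\sum_{j\ge1}h_j(m)\sigma^{-j}, \tag{5}$$
$$\lambda_k(m)=\frac{\pi^2}{L^2}\Big(k+m+\frac12\Big)^2+\alpha m^2+\beta+\frac{b(m)}{k^2}+O(k^{-3}). \tag{6}$$
*For $g=g_U$, the constant $\alpha$ is the mean of $U$.*

*Proof.* We use the uniform Bessel expansion of [O, Ch. 12]. On $(0,L/2]$ write $V_m=(m^2-\frac14)s^{-2}+W$, with $W$ smooth, even and affine in $m^2$. Put $\lambda=\tau^2$ and
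$$Y_0=\Gamma(m+1)(2/\tau)^m\sqrt s\,J_m(\tau s).$$
The series $PY_0+QY_0'$, with $P=\sum P_i\lambda^{-i}$ and $Q=\sum Q_i\lambda^{-i}$, formally solves $H_mY=\lambda Y$ if $P_0=1$, $Q_0=0$ and
$$2Q_{i+1}'=P_i''-WP_i+2(m^2-\tfrac14)s^{-1}(Q_i/s)',\qquad 2P_i'=WQ_i-Q_i''.$$
Impose $P_i(0)=Q_i(0)=0$ for $i\ge1$. By induction $P_i$ is even, $Q_i$ is odd, and both are smooth in $s$ and polynomial in $m$.

Truncation at order $N$ leaves an error $O(\lambda^{-N})Y_0$ in the equation. The Volterra error bounds in [O] then give, as $\lambda\to\pm\infty$,
$$f^{1/2}\varphi_-\sim c_-^{-m/2}\,\frac{PY_0+QY_0'}{1+(m+\frac12)Q'(0)},$$
and the expansion may be differentiated in $s$.

Do the same at the other pole. Insert Hankel's expansions, whose coefficients are polynomial in $m$, and take the Wronskian at $s=L/2$. For $\lambda=-\sigma^2$ this gives (5). Since $Q_1=-\frac12\int_0^sW$, the coefficient $h_1$ is half the Hadamard finite part of $\int_0^LV_m$. So $2h_1/L$ has the form $\alpha m^2+\beta$. The finite part of $\int_0^\pi\sin^{-2}s\,ds$ is zero, which identifies $\alpha$.

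For $\lambda=\tau^2>0$, each solution is the sum of the two formal series with $\sigma=\pm i\tau$. The cross terms in the Wronskian vanish to all orders, because they are constant in $s$ and carry a factor $e^{\pm2i\tau s}$. So $A(m,\tau^2)$ is a positive multiple of
$$\cos\big(L\tau-\pi m-h_1\tau^{-1}+h_3\tau^{-3}\big)+O(\tau^{-5}).$$
Finally, $V_m$ differs by a bounded function from $(m^2-\frac14)(\pi/L)^2\sin^{-2}(\pi s/L)$. That potential has eigenvalues $(\pi/L)^2(k+m+\frac12)^2$. The min–max principle fixes the numbering of the zeros, and (6) follows. ∎

**Lemma 3.** *Fix $\zeta>0$, put $w=\zeta^2+\rho$, and let $(m,\lambda)=(\zeta\sigma,-\sigma^2)$. As $\sigma\to+\infty$,*
$$y_-(x)=\zeta^{1/2}w^{-1/4}\exp\Big(\sigma\int_{-\infty}^x(\sqrt w-\zeta)\Big)\big(1+O(\sigma^{-1})\big),\qquad \varphi_-'=O(\sigma\varphi_-),$$
*and symmetrically for $\varphi_+$. Moreover*
$$\log\frac A{2m}=\sigma\int(\sqrt w-\zeta)\,dx+\frac1{2\sigma}\int\Big(\frac q{w^{1/2}}+\frac{\rho'^2}{16w^{5/2}}\Big)dx+O(\sigma^{-2}). \tag{7}$$

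*Proof.* The Liouville substitution $d\eta=\sqrt w\,dx$, $Z=w^{1/4}u$ turns (2) into
$$-Z_{\eta\eta}+\Omega Z=-\sigma^2Z,\qquad \Omega=\frac qw+\frac{(w^{1/4})_{\eta\eta}}{w^{1/4}}. \tag{8}$$
The potential $\Omega$ is independent of $\sigma$ and decays exponentially. By the Volterra equation, its left Jost solution is $e^{\sigma\eta}(1+O(1/\sigma))$, with logarithmic derivative $\sigma+O(1)$. After division by $e^{\sigma\eta}$, its limit at $+\infty$ is $1+\frac1{2\sigma}\int\Omega\,d\eta+O(\sigma^{-2})$. Now use $A/2m=y_-(+\infty)$ and integrate by parts in $\int\Omega\,d\eta$. ∎

## 3. Proof of Theorem 2: reduction to two cases

Tildes denote objects attached to $\tilde g$.

For a label $m$ in the given set, Hadamard's theorem shows that $\tilde A(m,\cdot)/A(m,\cdot)$ is constant. By (5), $\tilde L=L$ and the constant is $(c_-c_+/\tilde c_-\tilde c_+)^{m/2}$. By (3) it tends to $1$ as $m\to\infty$. Hence
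$$c_-c_+=\tilde c_-\tilde c_+ \tag{9}$$
and the constant is $1$.

For fixed $\lambda$, the function $(A-\tilde A)/m$ is bounded and holomorphic in $\operatorname{Re}m>1$. Its zeros violate the Blaschke condition. Therefore
$$A\equiv\tilde A. \tag{10}$$

Expand the two integrals in (7) in powers of $1/\zeta$. The first determines $\int\rho^k$ for all $k\ge1$. The second determines, for $k\ge2$,
$$\int q\rho^k+\frac{k(k-1)}{12}\int\rho^{k-2}\rho'^2=\Big(\frac{k(k-1)}{12}-\frac\nu2\Big(k-\frac\nu2\Big)\Big)\int\rho^{k-2}\rho'^2-\nu^2\int\rho^k .$$
So $\int\rho^{k-2}\rho'^2$ is determined for all large $k$. By the Weierstrass theorem, the push-forward measures $\rho_*(dx)$ and $\rho_*(\rho'^2dx)$ on $(0,\infty)$ are the same for both metrics.

A small value $r>0$ has exactly two preimages $x_-(r)<x_+(r)$ under $\rho$. Put $p_\pm(r)=|\rho'(x_\pm(r))|$. These functions are smooth up to $r=0$, since
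$$2zR_\pm'(z)=p_\pm(R_\pm(z)). \tag{11}$$
The two measures have densities $1/p_-+1/p_+$ and $p_-+p_+$. Thus, for small $r$,
$$\{p_-(r),p_+(r)\}=\{\tilde p_-(r),\tilde p_+(r)\},\qquad x_+(r)-x_-(r)=\tilde x_+(r)-\tilde x_-(r). \tag{12}$$

**Case I: $p_-$ and $p_+$ have different Taylor series at $0$.** Then $p_-(r)\ne p_+(r)$ for all small $r>0$. By continuity, after reflecting $\tilde\rho$ if necessary, $\tilde p_\pm=p_\pm$ near $0$. So $\tilde\rho$ is a translate of $\rho$ near each end, and the two translations agree by (12). We may therefore assume that $\rho-\tilde\rho$ has compact support.

**Case II: the Taylor series agree.** By (12), all four functions $p_\pm,\tilde p_\pm$ have the same Taylor series. By (9), we can translate $\rho$ and $\tilde\rho$ so that $c_-=c_+=\tilde c_-=\tilde c_+$. Equation (11) determines the higher Taylor coefficients of $R_\pm$ recursively. So all four functions $R_\pm,\tilde R_\pm$ have the same Taylor series.

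## 4. Case I

Suppose $\rho\ne\tilde\rho$, and let $[x_0,x_1]$ be the convex hull of the support of $\rho-\tilde\rho$. We show that $p_-=p_+$ near $0$, which is a contradiction.

Fix $\lambda=-\sigma^2$ with $\sigma\ge1$. Let $M,\tilde M$ be the transfer matrices of (2) from $x_0$ to $x_1$. Let $\mathbf u$ be the Cauchy data of $e^{-mx_0}\varphi_-$ at $x_0$, and $\mathbf v$ those of $e^{mx_1}\varphi_+$ at $x_1$. These nonzero vectors are the same for both metrics.

By (10), $[\mathbf v,(M-\tilde M)\mathbf u]=0$. Hence
$$(M-\tilde M)\mathbf u=\kappa(m)\,\mathbf v, \tag{13}$$
where $\kappa$ is holomorphic in $\operatorname{Re}m>0$ and continuous up to the boundary.

**Step 1: a bound on the imaginary axis.** Let $m=ik$ with $k\ne0$ real. Then $M-\tilde M$ is real, $[\mathbf u,\bar{\mathbf u}]=-2ik$ and $[\mathbf v,\bar{\mathbf v}]=2ik$. Taking the bracket of (13) with its conjugate gives
$$|\kappa(ik)|^2=-\det(M-\tilde M)\le\|M-\tilde M\|^2. \tag{14}$$

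To bound $M$, write (2) as $u''=Vu$, with $V=\sigma^2\rho+q-k^2$. Put $\omega=(V^2+\sigma^{8/3})^{1/4}$. For a real solution, the energy $E=\omega u^2+u'^2/\omega$ satisfies
$$\frac{|E'|}E\le\frac{|\omega'|}\omega+\Big|\omega+\frac V\omega\Big|\le2\sqrt{V_+}+C\sigma^{2/3}.$$
Since $1\le\omega\le C(\sigma+|k|)$, it follows that
$$\|M\|\le C(\sigma+|k|)\exp\big(\operatorname{Re}S(ik)+C\sigma^{2/3}\big),\qquad S(m):=\int_{x_0}^{x_1}\sqrt{m^2+\sigma^2\rho}\,dx .$$
Here $C$ is independent of $k$ and $\sigma$. The function $S$ is holomorphic in $\operatorname{Re}m>0$ and continuous up to the boundary.

By §3, $\rho$ and $\tilde\rho$ are equimeasurable on $[x_0,x_1]$. So $\tilde S=S$, and $\tilde M$ obeys the same bound.

**Step 2: a bound in the half-plane.** For fixed $\sigma$ and large $|m|$, we have $S(m)=(x_1-x_0)m+O(1)$. Also $M,\tilde M=O(|m|e^{(x_1-x_0)\operatorname{Re}m})$, $\mathbf u=O(|m|)$ and $\mathbf v_1\to1$.

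So $\kappa e^{-S}/(m+\sigma)$ grows at most polynomially. By (14) and the Phragmén–Lindelöf principle,
$$|\kappa(m)|\le C|m+\sigma|\exp\big(\operatorname{Re}S(m)+C\sigma^{2/3}\big)\qquad(\operatorname{Re}m\ge0). \tag{15}$$

**Step 3: comparison of the tails.** Now take $m=\zeta\sigma$ with $\zeta>0$ fixed, and put
$$\Theta_-=\int_{-\infty}^{x_0}(\sqrt w-\zeta),\qquad\Theta_+=\int_{x_1}^\infty(\sqrt w-\zeta),\qquad T=\int_{x_0}^{x_1}\sqrt w .$$
Suppose $\Theta_->\Theta_+$. By Lemma 3, the first components of $M\mathbf u$ and $\tilde M\mathbf u$ are comparable to $e^{\sigma(\Theta_-+T)}$. The second components are at most $O(\sigma)$ times larger. On the other hand, (13), (15) and Lemma 3 give
$$|M\mathbf u-\tilde M\mathbf u|\le e^{\sigma(\Theta_++T)+o(\sigma)} .$$
So the logarithmic derivatives of $\varphi_-$ and $\tilde\varphi_-$ at $x_1$ differ by $O(e^{-\delta\sigma})$, for some $\delta>0$.

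For each metric use the variable $\eta=\int_x^{x_1}\sqrt w$. Then $w^{1/4}\varphi_-$ is the decaying solution of (8) on $[0,\infty)$. Since $w$ and $\tilde w$ have the same jet at $x_1$, the Weyl functions of $\Omega$ and $\tilde\Omega$ at $-\sigma^2$ differ by $O(e^{-\delta\sigma})$.

Simon's local Borg–Marchenko theorem [S, Theorem 1.2] says that such an estimate, for real $\sigma\to+\infty$, forces $\Omega=\tilde\Omega$ on $[0,\delta/2]$.

By (2) and (8),
$$\Omega=\Big(\frac1{4w}+\frac\nu{2\rho}\Big)\rho_{\eta\eta}+G(\rho,\rho_\eta),$$
where $G$ is a smooth function depending only on $\nu$ and $\zeta$. The leading coefficient is positive, and the Cauchy data at $\eta=0$ agree. So $\rho=\tilde\rho$ as functions of small $\eta$. Since $x_1-x=\int d\eta/\sqrt w$, they also agree as functions of $x$ near $x_1$. This contradicts the choice of $x_1$.

Reflecting both metrics excludes $\Theta_+>\Theta_-$. Hence $\Theta_-=\Theta_+$ for all $\zeta>0$. Expanding in $1/\zeta$ gives
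$$\int_{-\infty}^{x_0}\rho^k=\int_{x_1}^\infty\rho^k\qquad(k\ge1).$$
The two tails are therefore equimeasurable, so $1/p_-=1/p_+$ near $0$. This is the required contradiction, and $\rho=\tilde\rho$ in Case I.

## 5. Case II

Here the pairing in (12) may switch infinitely often as $r\to0$, so a different argument is needed. Put
$$B(m,\lambda)=[\varphi_+(-m),\varphi_-(m)].$$
Reflecting $\rho$ fixes $A$ and replaces $B(m)$ by $B(-m)$. Since $[\varphi_\pm(m),\varphi_\pm(-m)]=\pm2m$, the Plücker identity and (10) give
$$B(m)B(-m)=A(m)A(-m)+4m^2=\tilde B(m)\tilde B(-m). \tag{16}$$
We shall show that the sums agree as well, that is, that
$$X(m,\lambda):=B(m)+B(-m)-\tilde B(m)-\tilde B(-m)$$
vanishes identically.

Define $\gamma_k(m)=(\ell_k^-)^2+(\ell_k^+)^2$. By (4) and the implicit function theorem, it is real-analytic for $m>0$.

**Step 1: $\gamma_k=\tilde\gamma_k$ at the positive integers.** In Case II the four polynomials $C_j^\pm,\tilde C_j^\pm$ of Lemma 1 coincide; call them $C_j$. So the four functions $B(\pm m),\tilde B(\pm m)$ have the same residue $C_j(\lambda)A(j,\lambda)$ at $m=j$. Thus $X$ is holomorphic there.

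Comparing coefficients of $(m-j)^{-1}$ in (16) gives
$$C_j(\lambda)A(j,\lambda)X(j,\lambda)=0 .$$
The first two factors are not identically zero, so $X(j,\lambda)=0$ for every $\lambda$.

For non-integer $m>0$ and $\lambda=\lambda_k(m)$, we have $\ell_k^-\varphi_-=\ell_k^+\varphi_+$. Hence $B(\pm m)=-2m(\ell_k^+/\ell_k^-)^{\pm1}$. By (4),
$$X(m,\lambda_k(m))=2m\,\partial_\lambda A(m,\lambda_k(m))\,\big(\gamma_k(m)-\tilde\gamma_k(m)\big).$$
Letting $m\to j$ gives $\gamma_k(j)=\tilde\gamma_k(j)$.

**Step 2: interpolation in $m$.** We use a heat kernel at the poles, with time proportional to $1/m$.

**Lemma 4.** *For $0<t\le1$, the function*
$$K_t(m)=\sum_k\gamma_k(m)\,e^{-2t(\lambda_k(m)+C_0)/m}\qquad(m>1)$$
*extends holomorphically to $\mu:=\operatorname{Re}m>1$. There it satisfies $|K_t(m)|\le\big(C|m|/(t\mu)\big)^{2\mu+4}$.*

*Proof.* Put $v=q/\rho+C_0$, a bounded nonnegative function. On $H^1(\mathbb R)\subset\mathcal H$ consider the form
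$$\frac1m\int\big(|u'|^2+v\rho|u|^2\big)dx+m\int|u|^2dx .$$
It is closed, holomorphic in $m$, and takes values in the sector $|\arg z|\le|\arg m|$. The associated operator is $T=(m\rho)^{-1}(-\partial_x^2+m^2+v\rho)$.

By the theory of sectorial forms [K, Chs. VI, VII, IX], $e^{-zT}$ is a holomorphic contraction semigroup in the sector $|\arg z|<\frac\pi2-|\arg m|$, and it depends holomorphically on $m$. This sector contains the open disc with centre $t$ and radius $t\mu/|m|$. Cauchy's estimate gives
$$\|T^ie^{-tT}\|\le i!\,\big(|m|/(t\mu)\big)^i . \tag{17}$$

If $u$ is in the domain of every power of $T$, then
$$u(x)=\frac12\int e^{-m|x-x'|}\,\big(\rho\,(Tu-vu/m)\big)(x')\,dx' . \tag{18}$$
Put $N_{a,j}=\max_{i\le j}\sup_xe^{-ax}|T^iu(x)|$. Apply (18) to each $T^iu$, using $\rho\in L^1$ and $\rho\le Ce^x$. This gives
$$N_{0,j}\le C\max_{i\le j+1}\|T^iu\|,\qquad N_{a,j}\le\frac C{\mu-a}\,N_{a-1,j+1}\quad(1\le a<\mu).$$
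Choose the integer $J\ge0$ with $\frac12\le\mu-J<\frac32$. Then $\prod_{a=1}^J(\mu-a)\ge J!/2^J$, and $\int e^{(J-\mu)x}\rho\,dx\le C$. One more use of (18) yields
$$\sup_xe^{-\mu x}|u(x)|\le CN_{J,1}\le\frac{C^{J+2}}{J!}\max_{i\le J+2}\|T^iu\| .$$
Dominated convergence in (18) also shows that $e^{-mx}u(x)$ has a limit as $x\to-\infty$.

Combining this with (17), the functional
$$\Lambda_m(h)=\lim_{x\to-\infty}e^{-mx}(e^{-tT}h)(x)$$
has norm at most $(C|m|/(t\mu))^{\mu+2}$ on $\mathcal H$. For fixed $h$ it is a locally bounded limit of holomorphic functions of $m$, so it is holomorphic.

Write $\Lambda_m(h)=\int\psi_mh\rho\,dx$. Then $m\mapsto\psi_m\in\mathcal H$ is weakly holomorphic, hence holomorphic. So $\int\psi_m^2\rho\,dx$ is holomorphic and bounded by $\|\Lambda_m\|^2$. For real $m$, Parseval's identity shows that it equals
$$\sum_k(\ell_k^-)^2e^{-2t(\lambda_k+C_0)/m}.$$
Adding the contribution of the other pole proves the lemma. ∎

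Since $(|m|/2\mu)^{2\mu}\le e^{|m|}$, the function $K_t-\tilde K_t$ has exponential type in $\operatorname{Re}m\ge2$. It grows polynomially on the boundary line, and it vanishes at the integers by Step 1. By Carlson's theorem it is zero.

Uniqueness of Dirichlet series in $t$, followed by analyticity in $m$, now gives
$$\gamma_k(m)=\tilde\gamma_k(m)\qquad\text{for all }k\ge0,\ m>0. \tag{19}$$

**Step 3: $X\equiv0$.** Let $0<m<1$. Then $\varphi_+(m)\in\mathcal H$ for every $\lambda$, and
$$2m\,\varphi_+(m)=A(m)\varphi_-(-m)-B(-m)\varphi_-(m).$$
Take real $\lambda,\lambda'\notin\Sigma_m$. Compute $\int\rho\,\varphi_+(m,\lambda)\varphi_+(m,\lambda')\,dx$ in two ways: by Green's identity with this decomposition at $-\infty$, and by Parseval's identity with (4). The result is
$$\frac{B(-m,\lambda')}{A(m,\lambda')}-\frac{B(-m,\lambda)}{A(m,\lambda)}=2m(\lambda-\lambda')\sum_k\frac{(\ell_k^-)^2}{(\lambda_k-\lambda)(\lambda_k-\lambda')}.$$
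By reflection, the same identity holds with $B(m)$ and $\ell_k^+$. By (19), $X/A$ is therefore independent of $\lambda$. By meromorphic continuation this holds for all $m$.

Now $X$ is even in $m$. If $X\not\equiv0$, it follows that $A(-m,\lambda)/A(m,\lambda)$ is independent of $\lambda$. But Lemma 1 gives
$$\lim_{m\to1}(m-1)^2\frac{A(-m,\lambda)}{A(m,\lambda)}=C_1(\lambda)^2,$$
which is not constant. Hence $X\equiv0$.

**Step 4: conclusion.** From $X\equiv0$ and (16),
$$\big(\tilde B(m)-B(m)\big)\big(\tilde B(m)-B(-m)\big)=0$$
on the connected set $\{|\operatorname{Re}m|<1\}\times\mathbb C$. So one factor vanishes identically. After a reflection, $\tilde B=B$.

For imaginary $m$, the quotient $-B/A$ is the reflection coefficient of the potential $q-\lambda\rho$. For $\lambda$ sufficiently negative, this potential and its counterpart for $\tilde g$ are nonnegative and decay exponentially. Such potentials have no bound states and are determined by their reflection coefficients (Faddeev; see [DT]).

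Using two such values of $\lambda$ gives $\rho=\tilde\rho$. This proves Theorem 2. ∎

**Remark (orbifolds).** For $n=2$ we may allow cone points of orders $a_\pm$, so that $\rho=R_\pm(e^{\mp2x/a_\pm})$. Here $q=0$ and $A(m,0)=2m$, so (10) follows without Lemma 2. The proof of (12) is unchanged. Since $p_\pm\sim2r/a_\pm$, the orders are determined.

If the orders differ, §4 applies, since it needs only exponential decay at the ends. If both equal $a$, the substitution $x=ax'$ reduces the problem to smooth spheres with labels $am$. So Theorem 2 holds for all compact toric Kähler orbifolds of complex dimension one.

## 6. Proof of Theorem 1

Let $g=g_U$, and consider three conditions. In this section $m$ and $m'$ always denote labels.

**(G1)** $\alpha\ne0$.

**(G2)** The numbers $\lambda_k(m)$ with $(k,m)\ne(0,\nu)$ are linearly independent over $\mathbb Q$.

**(G3)** Let $\theta\in\mathbb Q$, $C\in\mathbb N$ and $E_k=(k+\theta)^2$. Then there are only finitely many $k$ for which one can find $m\ne m'$, $\lambda\in\Sigma_m$ and $\lambda'\in\Sigma_{m'}$ with
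$$|\lambda-E_k|\le C,\qquad|\lambda'-E_{k+1}|\le C,\qquad|(\lambda-E_k)-(\lambda'-E_{k+1})|\le Ck^{-3}. \tag{20}$$

Theorem 1 follows from the next two propositions.

**Proposition 5.** *If $g$ satisfies (G1)–(G3), then every metric of revolution $\tilde g$ isospectral to $g$ is isometric to $g$.*

*Proof.* Suppose a sequence of eigenvalues of $g$ satisfies
$$\mu_k=(k+\theta)^2+c+bk^{-2}+O(k^{-3}),\qquad\theta\in\mathbb Q .$$
By (G3), its terms eventually have a single label $m$. Comparing with (6) gives
$$\theta-\nu-\tfrac12\in\mathbb Z,\qquad\mu_k=\lambda_{k+\theta-m-1/2}(m)\ \text{ for large }k,\qquad c=\alpha m^2+\beta. \tag{21}$$

*The length.* As in [BH], multiplicities detect invariant eigenfunctions. By (G2), each element of $\Sigma_\nu$ is a simple eigenvalue of $\Delta_g$. Any label other than $\nu$ forces multiplicity at least two, so $\Sigma_\nu\subset\tilde\Sigma_\nu$. Comparing the gaps between square roots in (6) gives $\tilde L=N\pi$ for an integer $N\ge1$.

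Apply (21) to $\mu_k=\tilde\lambda_{Nk+i}(\nu)$ for $i=0,1$. The two values of $\theta$ differ by $1/N$, and also by an integer. So $N=1$.

*The labels.* Apply (21) to $\mu_k=\tilde\lambda_k(m)$. For each $m$ we obtain a label $\iota(m)$ such that $\tilde\Sigma_m$ and $\Sigma_{\iota(m)}$ differ by finite sets, and
$$\alpha\,\iota(m)^2+\beta=\tilde\alpha m^2+\tilde\beta .$$
By (G1), $\iota(m)=\sqrt{am^2+a'}$ for constants $a\ge0$ and $a'$. Its second differences are integers tending to zero. So $\iota$ is affine for large $m$.

*The finite discrepancies.* Let $D_m=\mathbf 1_{\tilde\Sigma_m}-\mathbf 1_{\Sigma_{\iota(m)}}$. This is a finitely supported function on the spectrum of $g$, with values in $\{0,\pm1\}$. Hadamard's theorem gives
$$\frac{\tilde A(m,\lambda)}{A(\iota(m),\lambda)}=\text{const}\cdot\prod_z(z-\lambda)^{D_m(z)} .$$
Put $\lambda=-\sigma^2$ and take logarithms. Comparing the coefficients of $\log\sigma$ and $\sigma^{-2}$ with (5) gives
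$$\sum_zD_m(z)=\iota(m)-m,\qquad\sum_zzD_m(z)=\tilde h_2(m)-h_2(\iota(m)). \tag{22}$$

The last expression is a polynomial in $m$ for all $m\ge m_1$, say. A finite difference $\nabla^d$ in $m$ of high enough order annihilates it:
$$\sum_zz\,\nabla^dD_m(z)=0\qquad(m\ge m_1).$$
By (G2), $\nabla^dD_m(z)=0$ for each $z>0$. So $D_m(z)$ is a bounded polynomial in $m\ge m_1$, hence a constant. The value $D_m(0)$ is also eventually constant, because $\iota$ is eventually affine.

Thus $D_m$ is independent of $m$ for large $m$. By (22), $\iota(m)-m$ is then constant, so $\iota(m)\to\infty$. Since
$$\lambda_0(m)\ge(m^2-\nu^2)/\max f^2, \tag{23}$$
and likewise for $\tilde g$, the supports of the $D_m$ leave every bounded set. Therefore $D_m=0$ and $\iota(m)=m$ for large $m$. Theorem 2 now applies. ∎

**Proposition 6.** *Conditions (G1)–(G3) hold almost surely.*

*Proof.* Changing $U$ changes the potential (1) by a bounded function that depends analytically on $U$. The eigenvalues of $H_m$ are simple. So each $\lambda_k(m)$ is continuous on $\mathcal U$ and analytic on finite-dimensional slices, and the sets considered below are Borel.

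By Fubini's theorem, a Borel set has probability zero if, for some $i$, it meets every line in the direction $\cos(is)$ in a null set.

Condition (G1) holds almost surely because $\alpha=\xi_0$.

**Condition (G2).** Fix a nontrivial rational combination $\Phi=\sum c_i\lambda_i$, where $\lambda_i=\lambda_{k_i}(m_i)>0$, the pairs $(k_i,m_i)$ are distinct, and all $c_i\ne0$. We first show that $\Phi\not\equiv0$ on $\mathcal U$. Otherwise, by scaling, $\Phi$ vanishes for all metrics of revolution.

Put $\kappa_i=m_i^2-\nu^2$ and start from any metric. For all but finitely many values $r$ of $\rho$:

- the numbers $z_i=\kappa_i-r\lambda_i$ are distinct and nonzero;
- the numbers $d_i=2\nu\kappa_i-(2\nu+1)r\lambda_i$ are nonzero.

These conditions persist under $C^0$-small changes of the metric. So we may also assume that $\rho=r$ on an interval $I$.

The Rayleigh quotient is $\int\rho^\nu(F'^2+\kappa_iF^2)\,dx\big/\int\rho^{\nu+1}F^2dx$. Let $F_i$ be the normalized eigenfunctions. Varying $\rho$ inside $I$ gives
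$$\sum_ic_i\big(\nu(F_i'^2+\kappa_iF_i^2)-(\nu+1)r\lambda_iF_i^2\big)=0\quad\text{on }I .$$
On $I$ we have $F_i=a_ie^{\sqrt{z_i}x}+b_ie^{-\sqrt{z_i}x}$. So
$$\sum_i c_id_i\big(a_i^2e^{2\sqrt{z_i}x}+b_i^2e^{-2\sqrt{z_i}x}\big)$$
is constant on $I$. This contradicts the linear independence of exponentials.

Now let $\Phi(U)=0$. Some mixed derivative of $\Phi$ in the cosine directions is nonzero at $U$. Otherwise analyticity would make $\Phi$ vanish on a dense subset of $\mathcal U$.

Taking such a derivative of minimal order, we see that $U$ lies in one of the countably many sets $\{\partial^\gamma\Phi=0,\ \partial_i\partial^\gamma\Phi\ne0\}$. Each meets every line in the direction $\cos(is)$ in a countable set. There are countably many $\Phi$, so (G2) holds almost surely.

**Condition (G3).** Fix $\theta$, $C$ and a compact segment $\{U+t:t\in I\}\subset\mathcal U$. All bounds below are uniform in $t\in I$. By (1) and first-order perturbation theory, there is a constant $K$ such that
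$$|\partial_t\lambda_j(m)-m^2|\le K\qquad\text{for all }j,m. \tag{24}$$

We need the following counting estimate.

*Claim.* If $m=O(k)$, an interval of bounded length at height $O(k^2)$ contains $O(k^{15/16})$ points of $\Sigma_m$.

For $m<1$ this follows from the min–max comparison in Lemma 2. For $m\ge1$, the potential $V_m$ is uniformly bounded below, and we use Dirichlet–Neumann bracketing. The two end intervals of length $k^{-1/4}$ contribute $O(k^{3/4})$ eigenvalues up to height $O(k^2)$.

Divide the rest into $O(k^{7/8})$ intervals of length $h\le k^{-7/8}$. There $|V_m'|=O(k^{11/4})$, so $V_m$ oscillates by $O(k^{15/8})$ on each interval. On each one, the Neumann count at the top of the window exceeds the Dirichlet count at the bottom by $O(1+hk^{15/16})$. Summing proves the claim.

Choose $m_0\ge2K+2$. If (20) holds for infinitely many $k$ with both labels below $m_0$, then (6) gives $\alpha m^2=\alpha m'^2$ for some $m\ne m'$. So $\alpha=0$, which happens for at most one $t$.

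It remains to bound the measure of the set $I_k$ of $t\in I$ for which (20) holds with $\max(m,m')\ge m_0$. We treat $m>m'$; the other order is identical. By (23), $m=O(k)$. Write $\lambda=\lambda_j(m)$. Then $j=O(k)$, since $\lambda_j(m)\ge\lambda_j(\nu)\ge j^2-O(1)$.

Fix $j$, $m$ and $m'$. By (24), the first condition in (20) confines $t$ to an interval of length $O(m^{-2})$. On that interval each eigenvalue with label $m'$ moves by $O(1)$. By the claim, only $O(k^{15/16})$ of them can satisfy the second condition.

For each of these, (24) gives $\partial_t(\lambda-\lambda')\ge(m^2-m'^2)/2$. So the third condition holds on a set of measure $O(k^{-3}/(m^2-m'^2))$. Altogether,
$$|I_k|\lesssim k\cdot k^{15/16}\cdot k^{-3}\sum_{m'<m\le O(k)}\frac1{m^2-m'^2}\lesssim k^{-17/16}\log^2k .$$
This is summable. The Borel–Cantelli lemma, with a countable union over $\theta$, $C$ and segments, gives (G3) at almost every point of each line in the constant direction. ∎

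## 7. Proof of Theorem 3

The construction combines the classical homometric sets $S_1+S_2$ and $S_1-S_2$ with Fricke's trace identities [Ho]. We use the following consequence of the Cayley–Hamilton theorem: the trace of any word in two $2\times2$ matrices $M,J$ is a polynomial in
$$\operatorname{tr}M,\quad\operatorname{tr}J,\quad\operatorname{tr}JM,\quad\det M,\quad\det J .$$

After scaling and rotating, the lattice of the flat torus is generated by $(0,P)$ and $(L,y_0)$, with $L=10^{N+2}$. Let $D=\{-3,1,2\}$. Let $\psi_0\ge0$ be a smooth even function supported in $[-1,1]$, with its unique maximum at $0$.

For $\epsilon\in\{\pm1\}^N$, set $\psi_0^\epsilon=\psi_0$ and
$$\psi_i^\epsilon(x)=\sum_{d\in D}\psi_{i-1}^\epsilon(x-\epsilon_i\,d\,10^i),\qquad1\le i\le N .$$
Then $\psi_i^\epsilon$ is supported inside $I_i=[-10^{i+1}/2,\,10^{i+1}/2]$, and $\psi_i^{-\epsilon}(x)=\psi_i^\epsilon(-x)$.

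For any $\delta>0$, let $\rho_\epsilon$ be the $L$-periodic function equal to $1+\delta\psi_N^\epsilon$ on $[-L/2,L/2]$. Put
$$g_\epsilon=\rho_\epsilon(x)\,(dx^2+dy^2).$$
These metrics are invariant under translation in $y$, and they tend to the flat metric as $\delta\to0$.

**Isospectrality.** The eigenfunctions of weight $m\in(2\pi/P)\mathbb Z$ are $u(x)e^{imy}$, where
$$u''=(m^2-\lambda\rho_\epsilon)u,\qquad u(x+L)=e^{-imy_0}u(x).$$
By Floquet theory [E, Ch. 2], the eigenvalues, with multiplicity, are the zeros of the trace of the monodromy minus $2\cos(my_0)$. So it suffices to show that this trace is independent of $\epsilon$.

Put $J=\begin{pmatrix}0&1\\m^2-\lambda&0\end{pmatrix}$. The transfer matrix across a flat interval of length $a$ is $e^{aJ}$, a linear combination of $J$ and the identity. Let $M_i^\epsilon$ be the transfer matrix across $I_i$ for the density $1+\delta\psi_i^\epsilon$.

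We show by induction that $\operatorname{tr}M_i^\epsilon$ and $\operatorname{tr}JM_i^\epsilon$ are independent of $\epsilon$. This is clear for $i=0$.

Reflecting the density exchanges the two diagonal entries of the transfer matrix and fixes the other two. This preserves both traces, so we may assume $\epsilon_i=1$. Then $M_i^\epsilon$ is one fixed product of three copies of $M_{i-1}^\epsilon$ and matrices $e^{aJ}$. Since $\det M_{i-1}^\epsilon=1$, the trace identities complete the induction.

The full monodromy is conjugate to $e^{aJ}M_N^\epsilon$ with $a=L-10^{N+1}$. Its trace is therefore independent of $\epsilon$.

**Non-isometry.** An isometry from $g_\epsilon$ to $g_{\epsilon'}$ is a conformal diffeomorphism of the flat torus, hence a flat isometry. It therefore carries $\rho_\epsilon$ to $\rho_{\epsilon'}$.

The maxima of $\rho_\epsilon$ are the vertical lines over $S_\epsilon+L\mathbb Z$, where
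$$S_\epsilon=\Big\{\sum_{i=1}^N\epsilon_id_i10^i:\ d_i\in D\Big\}.$$
The set $S_\epsilon$ has diameter less than $L/10$ and barycentre $0$. It follows that $S_{\epsilon'}=\pm S_\epsilon$.

Decimal expansions with digits in $[-3,3]$ are unique, and $D\ne-D$. So $\epsilon'=\pm\epsilon$, and the family contains $2^{N-1}$ isometry classes. ∎

## References

- [AM] A. Abbondandolo, M. Mazzucchelli, *Length spectrum rigidity and flexibility of spheres of revolution with one equator*, arXiv:2601.16804.
- [BK] D. Barden, H. Kang, *Isospectral surfaces of genus two and three*, Math. Proc. Cambridge Philos. Soc. 153 (2012).
- [BT] R. Brooks, R. Tse, *Isospectral surfaces of small genus*, Nagoya Math. J. 107 (1987).
- [BH] J. Brüning, E. Heintze, *Spektrale Starrheit gewisser Drehflächen*, Math. Ann. 269 (1984).
- [Bu] P. Buser, *Isospectral Riemann surfaces*, Ann. Inst. Fourier 36 (1986).
- [CdV] Y. Colin de Verdière, *A semi-classical inverse problem II: reconstruction of the potential*, Progr. Math. 292 (2011).
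- [DKN] T. Daudé, N. Kamran, F. Nicoleau, *The anisotropic Calderón problem for singular metrics of warped product type*, arXiv:1805.05627.
- [DT] P. Deift, E. Trubowitz, *Inverse scattering on the line*, Comm. Pure Appl. Math. 32 (1979).
- [DGS1] E. Dryden, V. Guillemin, R. Sena-Dias, *Equivariant inverse spectral theory and toric orbifolds*, arXiv:1107.0986.
- [DGS2] E. Dryden, V. Guillemin, R. Sena-Dias, *Semi-classical weights and equivariant spectral theory*, arXiv:1401.8285.
- [DMS] E. Dryden, D. Macedo, R. Sena-Dias, *Recovering $S^1$-invariant metrics on $S^2$ from the equivariant spectrum*, arXiv:1501.02830.
- [E] M. S. P. Eastham, *The Spectral Theory of Periodic Differential Equations*, Scottish Academic Press, 1973.
- [GUW] V. Guillemin, A. Uribe, Z. Wang, *Spectral properties of semi-classical Toeplitz operators*, arXiv preprint, 2017.
- [HKLV] J. Henheik, V. Kaloshin, Y. Li, A. Vig, *Spectral rigidity of two-dimensional Liouville tori*, arXiv:2511.10398.
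- [Ho] R. Horowitz, *Characters of free groups represented in the two-dimensional special linear group*, Comm. Pure Appl. Math. 25 (1972).
- [K] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
- [O] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
- [S] B. Simon, *A new approach to inverse spectral theory, I. Fundamental formalism*, Ann. of Math. 150 (1999).
- [Z] S. Zelditch, *The inverse spectral problem for surfaces of revolution*, J. Differential Geom. 49 (1998).
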